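\documentclass[12pt,a4paper,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\up}{\mathsf{up}}
\newcommand{\down}{\mathsf{down}}
\newcommand{\idle}{\mathsf{idle}}
\newcommand{\inc}{\mathsf{inc}}
\newcommand{\dec}{\mathsf{dec}}
\newcommand{\zero}{\mathsf{zero}}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{claim}[lemma]{Claim}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}

\title[Finite equivalence of Markov chains is undecidable]{Finite equivalence and almost block isomorphism of Markov chains are undecidable}
\author{Claude}
\date{Autonomous unpublished manuscript}
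\keywords{Markov chains, finite equivalence, almost block isomorphism, beta function, shifts of finite type, weighted automata, undecidability.}
\subjclass[2020]{Primary 37B10; Secondary 03D35, 37A35, 60J10, 68Q45}

\begin{document}

\begin{abstract}
We show that no algorithm decides whether two mixing Markov chains with rational transition probabilities are finitely equivalent, that is, whether they have a common Markov extension by bounded-to-one block codes. The problem is complete for the recursively enumerable sets. It remains so when one of the chains is fixed and the other has the same beta function. This gives a negative answer, in the algorithmic sense, to the classification problem of Parry and Tuncel.

As applications we show that no effective list of decidable invariants, such as the scaffolds of Marcus and Tuncel, is complete for finite equivalence, and that the size of a smallest common extension has no computable bound.

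We also show that almost block isomorphism is undecidable, and that both relations are undecidable for pairs of chains with the same stochastic zeta function.
\end{abstract}

\maketitle

\section{Introduction}

Parry proved in \cite{Pa} that two irreducible shifts of finite type have a common bounded-to-one extension of finite type if and only if they have the same entropy. Adler and Marcus \cite{AM} showed that if the periods also agree, then the two maps can be chosen to be one-to-one almost everywhere. In \cite{PT}, Parry and Tuncel took up the corresponding problem for Markov chains, where the maps must also preserve the measures. They called the resulting relation \emph{finite equivalence}, and conjectured that Tuncel's beta function \cite{Tu} is a complete invariant for it.

Marcus and Tuncel disproved this conjecture in \cite{MT1}. They associated a polytope to a Markov chain and showed that the chains induced on its faces give rise to a whole \emph{scaffold} of further invariants. In \cite{MT2} they proved that the beta function does suffice when one of the two chains is a Bernoulli shift, and in \cite{MT3} they characterised the chains which admit right-closing codes onto a given Bernoulli shift. For two general Markov chains, to our knowledge, neither a complete set of invariants nor a decision procedure has been found.

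In the present paper we prove that there is no decision procedure. We construct a mixing Markov chain with rational transition probabilities whose finite equivalence class is a complete recursively enumerable set (Theorem~\ref{main} and Corollary~\ref{complete}). The chains we compare it with all have the same beta function, and those which are finitely equivalent to it are even almost block isomorphic to it.

The proof rests on a necessary condition and a sufficient condition for finite equivalence. If two chains are finitely equivalent, then each path of one is followed by a path of the other whose weight stays within bounded distance of its own at all times (Corollary~\ref{track}). Conversely, a bijection between first return loops which preserves lengths and weights, and which can be recognised by a finite automaton, gives an almost block isomorphism (Proposition~\ref{regular}). We associate a Markov chain to every regular language of counter operations by reversing the order of two commuting loops after each word of the language. This does not change the beta function. We then show that the reversal can be undone by a finite automaton if the counter operations soon become inconsistent, and that it violates the necessary condition if they can stay consistent for arbitrarily long (Theorem~\ref{dichotomy}).

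Two ingredients come from elsewhere. The criterion for a bounded-to-one code to preserve Markov measures is due to Parry and Tuncel; we include a short proof, using the passage from positivity on periodic orbits to a non-negative representative found in \cite{BH} and \cite{CEOR}. The use of a weighted automaton to catch a false step in a claimed computation of a counter machine is adapted from \cite{ABK} and \cite{DDGRT}.

As applications, we show that finite equivalence cannot be characterised by any effective list of decidable invariants (Corollary~\ref{invariants}), that common extensions have no computable size bound (Corollary~\ref{size}), and that the problem stays undecidable when the two chains have the same weights of periodic points (Corollary~\ref{zeta}).

\section{Definitions and notation}

This section fixes our conventions for \emph{Markov chains}, \emph{finite equivalence}, \emph{automata} and \emph{counter machines}. We refer to \cite{LM} for the basic theory of shifts of finite type.

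\subsection{Markov chains}\label{chains}

All graphs are finite and directed, and may have loops and parallel edges. An edge $e$ has source $s(e)$ and terminus $t(e)$, and $|\gamma|$ denotes the length of a path $\gamma$. A graph is \emph{irreducible} if it is strongly connected and has an edge. We write $X_G$ for the two-sided edge shift of $G$.

A \emph{weighted graph} is a graph with a positive real number $\wt(e)$ on each edge. The weight of a path is the product of the weights of its edges. For $\tau\in\RR$, we let $W_G(\tau)$ be the matrix whose $(p,p')$ entry is the sum of $\wt(e)^\tau$ over the edges from $p$ to $p'$.

A \emph{Markov chain} is an irreducible weighted graph $G$ for which $W_G(1)$ has spectral radius $1$. If $r$ is a positive vector with $W_G(1)r=r$, then
\[
P(e,f):=\wt(f)\,r_{t(f)}/r_{s(f)}\qquad (t(e)=s(f))
\]
is a stochastic matrix indexed by the edges of $G$, and we let $\mu_G$ be the corresponding stationary Markov measure on $X_G$. Up to a block isomorphism, every irreducible finite-state Markov chain arises in this way, by using its transition probabilities as weights. We call $G$ \emph{rational} if its weights are rational. In that case $P$ is a rational matrix which can be computed from $G$. If $G$ has a loop, then $\mu_G$ is mixing.

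We shall use the standard fact that $\mu_G$ is the only invariant probability measure $\nu$ on $X_G$ with
\begin{equation}\label{equilibrium}
h(\nu)+\int\log\wt(x_0)\,d\nu(x)=0,
\end{equation}
where $h$ denotes entropy (see \cite{PT2}).

\subsection{Finite equivalence}

A \emph{code} is a continuous map which commutes with the shifts. Two Markov chains $G$ and $G'$ are \emph{finitely equivalent} if there are a Markov chain $C$ and bounded-to-one surjective codes $X_C\to X_G$ and $X_C\to X_{G'}$ which carry $\mu_C$ to $\mu_G$ and $\mu_{G'}$, respectively. This is an equivalence relation \cite{PT}. If both codes can be chosen to be one-to-one almost everywhere, then $G$ and $G'$ are \emph{almost block isomorphic}.

A \emph{diamond} for a graph homomorphism is a pair of distinct paths with the same source, the same terminus and the same image. The code induced by a homomorphism between irreducible graphs is bounded-to-one if and only if there are no diamonds \cite[Section 8.1]{LM}. A bounded-to-one code preserves the entropy of every invariant measure.

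\subsection{First return loops and the beta function}\label{loops}

Let $o$ be a vertex of an irreducible weighted graph $G$. A \emph{first return loop} is a non-empty path from $o$ to $o$ which does not visit $o$ in between. The graph $G$ is a Markov chain if and only if the weights of the first return loops add up to $1$.

The \emph{beta function} $\beta_G(\tau)$ is the spectral radius of $W_G(\tau)$. It is the unique $\lambda>0$ with $\sum_\gamma\wt(\gamma)^\tau\lambda^{-|\gamma|}=1$, where $\gamma$ ranges over the first return loops.

Let $c$ be a closed path. By irreducibility, there are paths $\eta$ and $\eta'$ such that
\begin{equation}\label{through}
\text{$\eta c\eta'$ and $\eta\eta'$ are both concatenations of first return loops.}
\end{equation}
The subgroup $\Lambda_G$ of $\ZZ\times\RR_{>0}$ generated by the pairs $(|c|,\wt(c))$, with $c$ a closed path, is therefore generated by the pairs coming from first return loops. This group determines the classical invariants $\Gamma$, $\Delta$ and $c\Delta$ (see \cite{MT1}).

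\subsection{Automata}

An \emph{automaton} over an alphabet $\Sigma$ is a graph with sets of initial and accepting vertices, whose edges are labelled by letters and carry weights. Its vertices are called \emph{states} and its edges \emph{transitions}. A \emph{run} on a word $w$ is a path which starts at an initial state and is labelled by $w$. It is \emph{accepting} if it ends at an accepting state. Deterministic automata will always have all their weights equal to $1$.

\subsection{Counter machines}\label{machines}

From now on we let
\[
\Sigma:=\{\inc_1,\inc_2,\dec_1,\dec_2,\zero_1,\zero_2,\flat\}.
\]
For $j\in\{1,2\}$ and a word $w$, we let $c_j(w)$ be the number of occurrences of $\inc_j$ in $w$ minus the number of occurrences of $\dec_j$. A word is \emph{legal} if, for $j=1,2$, we have $c_j(w')>0$ whenever $w'\dec_j$ is a prefix of it, and $c_j(w')=0$ whenever $w'\zero_j$ is a prefix of it. Notice that $c_j(w)\ge0$ if $w$ is legal. A word is \emph{minimally illegal} if it is not legal but all its proper prefixes are.

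A \emph{two-counter machine} $M$ is a labelled graph with an initial vertex, in which each vertex has one of the following: no outgoing edge; a single outgoing edge, labelled $\inc_j$; or two outgoing edges, labelled $\dec_j$ and $\zero_j$. The paths from the initial vertex which have a legal label are exactly the initial segments of one maximal such path, the \emph{computation} of $M$. We say that $M$ \emph{halts} if its computation is finite. The set of halting machines is a complete recursively enumerable set \cite{Mi}.

\section{Finite equivalence and weights of paths for general Markov chains}

In this section we obtain the two conditions for finite equivalence which we need. Both follow from Proposition~\ref{criterion}, which is a form of the results of \cite{PT} and \cite{PT2}.

A \emph{certificate} for two Markov chains $G$ and $G'$ consists of an irreducible graph $C$ and graph homomorphisms $\varphi:C\to G$ and $\varphi':C\to G'$ such that
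\begin{enumerate}
\item $\varphi$ and $\varphi'$ have no diamonds and are surjective on finite paths, and
\item $\wt(\varphi(c))=\wt(\varphi'(c))$ for every closed path $c$ in $C$.
\end{enumerate}

\begin{proposition}\label{criterion}
Two Markov chains $G$ and $G'$ are finitely equivalent if and only if they have a certificate. The codes induced by a certificate implement a finite equivalence.
\end{proposition}

\begin{proof}
Suppose $G$ and $G'$ are finitely equivalent. After passing to a higher block presentation of the common extension $C$, and composing with powers of the shift, we may assume that the two codes are induced by graph homomorphisms $\varphi$ and $\varphi'$. Then (1) holds.

Let $c$ be a closed path in $C$. The $\mu_C$-measure of the cylinder of $c^n$ is at most the $\mu_G$-measure of the cylinder of $\varphi(c)^n$. Taking $n$th roots and letting $n\to\infty$ gives $\wt(c)\le\wt(\varphi(c))$. Thus the function $f(e):=\log\wt(\varphi(e))-\log\wt(e)$ has a non-negative sum along every closed path.

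We now argue as in \cite[Proposition 3.3]{BH} and \cite[Section 4]{CEOR}. Fix a vertex of $C$, and let $g(p)$ be the least sum of $f$ along a path from this vertex to $p$. Then
\[
f(e)+g(s(e))-g(t(e))\ge0
\]
for every edge $e$. By \eqref{equilibrium}, the integral of the left-hand side with respect to $\mu_C$ is $h(\mu_C)-h(\mu_G)=0$. Since every edge has positive measure, the left-hand side vanishes identically. Hence $\wt(c)=\wt(\varphi(c))$ for every closed path $c$. The same holds for $\varphi'$, so (2) holds.

Suppose conversely that we are given a certificate, and give each edge $e$ of $C$ the weight $\wt(\varphi(e))$. By (1), every path in $G$ has at least one and at most boundedly many preimages. So $W_C(1)$ has spectral radius $1$, and $C$ is a Markov chain. The two induced codes are bounded-to-one and surjective. By (2), the function $\log\wt\circ\varphi'$ differs from the logarithm of the weight of $C$ by a coboundary. The images of $\mu_C$ therefore satisfy \eqref{equilibrium} for $G$ and $G'$, respectively, so they are $\mu_G$ and $\mu_{G'}$.
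\end{proof}

For a path $\gamma=e_0e_1\cdots e_{n-1}$ and $0\le i\le j\le n$, we write $\gamma_{[i,j)}:=e_i\cdots e_{j-1}$.

\begin{corollary}\label{track}
Suppose $G$ and $G'$ are finitely equivalent. Then there is a finite set $S\subseteq\RR_{>0}$ with the following property. For every path $\gamma$ in $G$ there is a path $\gamma'$ in $G'$ of the same length such that
\[
\wt(\gamma'_{[i,j)})/\wt(\gamma_{[i,j)})\in S\qquad\text{for }0\le i\le j\le|\gamma|.
\]
\end{corollary}

\begin{proof}
Choose a certificate. By (2) and the irreducibility of $C$, the ratio $\wt(\varphi'(\eta))/\wt(\varphi(\eta))$ depends only on the endpoints of the path $\eta$. Let $S$ be the set of these ratios. Given $\gamma$, choose $\eta$ with $\varphi(\eta)=\gamma$ and let $\gamma':=\varphi'(\eta)$.
\end{proof}

Let $G$ and $G'$ be Markov chains with distinguished vertices, and let $\theta$ be a length-preserving bijection from the first return loops of $G$ to those of $G'$. We say that $\theta$ is \emph{regular} if
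\[
R_\theta:=\{(e_1,f_1)\cdots(e_n,f_n):\theta(e_1\cdots e_n)=f_1\cdots f_n\}
\]
is a regular language over the alphabet of pairs of edges.

\begin{proposition}\label{regular}
If there is a regular bijection $\theta$ which preserves weights, then $G$ and $G'$ are almost block isomorphic.
\end{proposition}

\begin{proof}
Take the minimal deterministic automaton of $R_\theta$, and delete the state from which no word is accepted. Because the words of $R_\theta$ are pairs of first return loops, no transition enters the initial state, and there is a single accepting state, which no transition leaves. Identify these two states, call the resulting vertex $o$, and let $C$ be the resulting irreducible graph. The two coordinates of the labels give graph homomorphisms $\varphi:C\to G$ and $\varphi':C\to G'$. Each of them maps $o$, and no other vertex, to the distinguished vertex, and each is a bijection on first return loops.

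Every path in $G$ or $G'$ is part of a concatenation of first return loops, so $\varphi$ and $\varphi'$ are surjective on finite paths. A diamond could be extended to two distinct paths from $o$ to $o$ with the same image, so there are no diamonds. The equality $\wt(\varphi(c))=\wt(\varphi'(c))$ holds when $c$ is a first return loop, and hence by \eqref{through} for every closed path. We thus have a certificate.

Almost every point of $X_G$ visits the distinguished vertex infinitely often in both directions, and such a point has only one preimage. The same is true for $X_{G'}$. The result now follows from Proposition~\ref{criterion}.
\end{proof}

\section{Finite equivalence for the Markov chains of regular languages}

In this section we associate a Markov chain $G_L$ to every regular language $L$ of non-empty words over $\Sigma$, and prove the following theorem. We say that a word is \emph{alternating} if it has positive even length and no two consecutive letters are equal.

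\begin{theorem}\label{dichotomy}
Let $L$ be a regular language of alternating words over $\Sigma$.
\begin{enumerate}
\item If only finitely many legal words are prefixes of words in $L$, then $G_\emptyset$ and $G_L$ are almost block isomorphic.
\item If $L$ contains infinitely many legal words, then $G_\emptyset$ and $G_L$ are not finitely equivalent.
\end{enumerate}
\end{theorem}

We begin with an automaton $\cN$ which does not depend on $L$, and describe its runs in Lemma~\ref{runs}. We then define $G_L$ and check in Lemma~\ref{same} that it is a Markov chain. Part (1) is proved by means of Proposition~\ref{regular}, and part (2) by means of Corollary~\ref{track}.

\subsection{An automaton which detects illegal words}

Let $u:=2$ and $v:=3$. The automaton $\cN$ has the states $\up$, $\down$, $\idle$, and $(j,+)$ and $(j,-)$ for $j\in\{1,2\}$. The initial states are $\up$ and the four states $(j,\pm)$. The accepting states are $\down$ and $\idle$. The transitions are listed below, where $\sigma$ ranges over $\Sigma$.
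\[
\begin{array}{lll}
\text{transition}&\text{letter}&\text{weight}\\ \hline
\up\to\up&\sigma&v\\
\up\to\down\text{ and }\down\to\down&\sigma&v^{-1}\\
(j,+)\to(j,+)&\sigma&u^{c_j(\sigma)}\\
(j,+)\to\idle&\dec_j&1\\
(j,-)\to(j,-)\text{ (two transitions)}&\sigma&u^{-c_j(\sigma)}\text{ and }u^{1-c_j(\sigma)}\\
(j,-)\to\idle&\zero_j&u\\
\idle\to\idle&\sigma&1
\end{array}
\]

\begin{lemma}\label{runs}
\leavevmode
\begin{enumerate}
\item Every word of positive even length has an accepting run of weight $1$.
\item Every minimally illegal word has a run of weight $1$ which ends at $\idle$.
\item Let $\rho$ be an accepting run on a legal word of length $n$. Then either $\wt(\rho)=u^m$ with $m\ge1$, or $\rho$ has a segment of weight $v^m$ with $|m|\ge n/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1): Stay at $\up$ for the first half of the word, and then move to $\down$.

(2) and (3): A run which leaves $(j,+)$ on the last letter of the prefix $w'\dec_j$ has weight $u^{c_j(w')}$. A run which leaves $(j,-)$ on the last letter of the prefix $w'\zero_j$ has weight $u^{1-c_j(w')+k}$, where $k$ can be any integer with $0\le k\le|w'|$.

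A minimally illegal word is either $w'\dec_j$ with $c_j(w')=0$, or $w'\zero_j$ with $1\le c_j(w')\le|w'|$. In the first case the run from $(j,+)$ has weight $1$. In the second case we start at $(j,-)$ and take $k=c_j(w')-1$. This proves (2).

If the word is legal, then both of the exponents above are at least $1$. Any other accepting run starts at $\up$, and consists of a segment of weight $v^k$ followed by a segment of weight $v^{-(n-k)}$. This proves (3).
\end{proof}

\subsection{The Markov chain $G_L$}

Let $a$, $b$, $x_o$ and $x_\sigma$ ($\sigma\in\Sigma$) be the reciprocals of the ten primes from $5$ to $37$. We shall also use three positive rational numbers $z$, $h_1$ and $h_2$, which are chosen below and do not depend on $L$.

Let $\cD$ be the minimal complete deterministic automaton of $L$. The graph $G_L$ is built from the following three kinds of pieces.

\emph{The base vertex.} There is a vertex $o$ with a \emph{waiting loop} of weight $x_o$, and two further loops of weights $h_1$ and $h_2$.

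\emph{The tails.} There are three \emph{tails} $T_{ab}$, $T_{ba}$ and $T_{bab}$. Each has three vertices $p_1,p_2,p_3$ of its own, edges $p_1\to p_2$ and $p_2\to p_3$ of weight $1$, an edge $p_3\to o$ of weight $z$, and a waiting loop of weight $a$ at $p_2$. In addition, there is a waiting loop of weight $b$ at $p_3$ in $T_{ab}$, at $p_1$ in $T_{ba}$, and at both $p_1$ and $p_3$ in $T_{bab}$.

\emph{The letter vertices.} Every transition $\xi$ of $\cD$ or $\cN$ is a vertex of $G_L$, called a \emph{letter vertex}. If $\xi$ is labelled $\sigma$, then this vertex has a waiting loop of weight $x_\sigma$. There is an edge of weight $z\wt(\xi)$ from $o$ to $\xi$ if $\xi$ starts at an initial state. There is also an edge of weight $z\wt(\xi)$ from $\xi'$ to $\xi$ whenever $\xi'\xi$ is a path in the automaton (if $\xi'=\xi$, this edge is not regarded as a waiting loop). Finally, there is an edge of weight $1$ from $\xi$ to the first vertex of
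\begin{itemize}
\item $T_{ba}$, if $\xi$ ends at an accepting state of $\cD$;
\item $T_{ab}$, if $\xi$ ends at a non-accepting state of $\cD$;
\item $T_{bab}$, if $\xi$ ends at an accepting state of $\cN$.
\end{itemize}

We delete any tail which cannot be reached from $o$. The resulting graph $G_L$ is irreducible.

We call a first return loop at $o$ an \emph{excursion} if it is not one of the three loops at $o$. An excursion follows a run of $\cD$ or $\cN$ on a non-empty word $w=\sigma_1\cdots\sigma_n$, and we say that it \emph{reads} $w$. It uses the waiting loop at the $m$th letter vertex some number $t_m\ge0$ of times. It then passes through a tail, where it waits $k$, $i$ and $l$ times at $p_1$, $p_2$ and $p_3$. Writing $t=(t_1,\dots,t_n)$, we denote the excursion by
\[
D(w,t;k,i,l)\qquad\text{or}\qquad N(\rho,t;k,i,l),
\]
according to whether it follows the run of $\cD$ on $w$ or an accepting run $\rho$ of $\cN$ on $w$. In the first case we must have $l=0$ if $w\in L$, and $k=0$ if $w\notin L$. There are no other restrictions. The length of the excursion is $n+4+\sum_mt_m+k+i+l$, and its weight is
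\begin{equation}\label{weight}
z^{n+1}a^ib^{k+l}\prod_{m=1}^nx_{\sigma_m}^{t_m},
\end{equation}
multiplied by $\wt(\rho)$ in the second case.

We now choose $z$, $h_1$ and $h_2$. The excursions of $G_\emptyset$ which read words of length $n$ have total weight at most $B^nz^{n+1}$, for some constant $B$ independent of $n$ and $z$. We can therefore fix a prime $q>37$ such that, for $z:=1/q$, the total weight $E$ of all excursions of $G_\emptyset$ satisfies $x_o+E<1$. The number $E$ is the value of a rational function with rational coefficients, so $h:=1-x_o-E$ is a positive rational number. Choose a prime $\ell>q$ which does not divide the denominator of $h$ and satisfies $1/\ell<h$, and let
\[
h_1:=1/\ell,\qquad h_2:=h-1/\ell.
\]
Then $h_1$ and $h_2$ have $\ell$-adic valuation $-1$, and all other edge weights have $\ell$-adic valuation $0$.

\begin{lemma}\label{same}
The graph $G_L$ is a mixing rational Markov chain which can be computed from an automaton for $L$. Moreover, $\beta_{G_L}=\beta_{G_\emptyset}$ and $\Lambda_{G_L}=\Lambda_{G_\emptyset}$.
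\end{lemma}

\begin{proof}
The weights of the first return loops of $G_\emptyset$ add up to $x_o+h_1+h_2+E=1$. Send $D(w,t;0,i,l)$ to $D(w,t;l,i,0)$ when $w\in L$, and send every other first return loop of $G_\emptyset$ to the loop of $G_L$ with the same name. By \eqref{weight}, this is a bijection which preserves lengths and weights. The lemma follows from Section~\ref{loops} and the fact that $G_L$ has a loop.
\end{proof}

The bijection in this proof moves a block of $l$ loops past a block of $i$ loops, and is in general not regular. We show next that it can sometimes be replaced by one which moves a single loop at a time.

\subsection{Languages with finitely many legal prefixes}

\begin{proof}[Proof of Theorem~\ref{dichotomy}(1)]
We first choose, for every $w\in L$, an accepting run $\rho_w$ of $\cN$ on $w$ of weight $1$. For each of the finitely many legal words in $L$ we use Lemma~\ref{runs}(1). Every other word in $L$ has a unique minimally illegal prefix $w'$. Only finitely many such prefixes occur, because each is obtained by adding one letter to a legal prefix. For each of them we fix a run as in Lemma~\ref{runs}(2). If $w=w'w''$, we let $\rho_w$ be this run on $w'$, followed by the run on $w''$ which stays at $\idle$. Since $L$ is regular, $\{\rho_w:w\in L\}$ is a regular language over the set of transitions of $\cN$.

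We define a map $\theta$ from the first return loops of $G_\emptyset$ to those of $G_L$. For $w\in L$ we let
\begin{align*}
\theta\bigl(D(w,t;0,i,l)\bigr)&:=N(\rho_w,t;0,i,l),\\
\theta\bigl(N(\rho_w,t;k,i,l)\bigr)&:=N(\rho_w,t;k+1,i,l-1)\qquad\text{if }l\ge1,\\
\theta\bigl(N(\rho_w,t;k,i,0)\bigr)&:=D(w,t;k,i,0).
\end{align*}
Every other first return loop is sent to the loop with the same name.

Fix $w\in L$, $t$, $i$ and $m=k+l$, and suppress $w$, $\rho_w$, $t$ and $i$ from the notation. In the list
\[
D(0,m),\ N(0,m),\ N(1,m-1),\ \dots,\ N(m,0),\ D(m,0),
\]
all terms but the last are excursions of $G_\emptyset$, all terms but the first are excursions of $G_L$, and $\theta$ sends each term to the next. So $\theta$ is a bijection. It preserves lengths, and it preserves weights by \eqref{weight} because $\wt(\rho_w)=1$.

It remains to check that $\theta$ is regular. An excursion and its image read the same word, move between letter vertices at the same times, and enter their tails at the same time. While reading this part of the pair, a finite automaton can check whether the word $w$ is in $L$ and whether a run of $\cN$ is equal to $\rho_w$. It thus knows which case of the definition applies, up to the alternative $l=0$ or $l\ge1$. In all cases except the second, the two excursions then wait and move simultaneously. In the second case the part of the image in $T_{bab}$ is obtained from that of the excursion by inserting the loop at $p_1$ at the beginning and deleting the last loop at $p_3$. This can be checked by remembering one edge at a time. Hence $R_\theta$ is a finite union of regular languages, and Proposition~\ref{regular} applies.
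\end{proof}

\subsection{Languages with infinitely many legal words}

In the rest of this section we assume that $L$ contains infinitely many legal words and that $G_\emptyset$ and $G_L$ are finitely equivalent, and we derive a contradiction.

Every edge weight other than $h_1$ and $h_2$ is a monomial in the thirteen multiplicatively independent numbers
\begin{equation}\label{variables}
u,\ v,\ z,\ a,\ b,\ x_o,\ x_\sigma\ (\sigma\in\Sigma).
\end{equation}
If $y$ is one of these numbers and $\gamma$ is a path, we let $\deg_y(\gamma)$ be the sum of the exponents of $y$ along $\gamma$, ignoring the loops of weight $h_1$ and $h_2$. Notice that $\deg_z(\gamma)$ counts the edges of $\gamma$ which enter $o$ from a tail, together with the edges which enter a letter vertex and are not waiting loops.

\begin{claim}\label{degrees}
There is a positive integer $K$ with the following property. For every path $\gamma$ in $G_\emptyset$ which avoids the loops of weight $h_1$ and $h_2$, there is a path $\gamma'$ in $G_L$ of the same length such that
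\begin{equation}\label{close}
\bigl|\deg_y(\gamma'_{[i,j)})-\deg_y(\gamma_{[i,j)})\bigr|\le K
\end{equation}
for all $y$ in \eqref{variables} and $0\le i\le j\le|\gamma|$.
\end{claim}

\begin{proof}
Let $S$ and $\gamma'$ be as in Corollary~\ref{track}. The $\ell$-adic valuation of $\wt(\gamma')/\wt(\gamma)$ is minus the number of times $\gamma'$ uses a loop of weight $h_1$ or $h_2$. This number is therefore bounded independently of $\gamma$. After these loops have been omitted from the weights, the ratios in Corollary~\ref{track} still lie in a finite set independent of $\gamma$. The claim follows because the numbers \eqref{variables} are multiplicatively independent.
\end{proof}

Choose a legal word $w=\sigma_1\cdots\sigma_n\in L$ with $n>2K$, and let $J:=(K+1)^2$. Let $\eta$ be the path which uses the waiting loop at $o$ exactly $K+1$ times, and let
\[
\delta:=D\bigl(w,(K+1,\dots,K+1);0,K+1,K+1\bigr),
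\]
which is an excursion of $G_\emptyset$. We apply Claim~\ref{degrees} to
\[
\gamma:=(\eta\delta)^J\eta
\]
and obtain a path $\gamma'$ in $G_L$.

Whenever $\gamma$ uses a waiting loop of weight $y$ for $K+1$ consecutive steps, it follows from \eqref{close} that $\gamma'$ uses a waiting loop of weight $y$ during at least one of these steps. In particular, we can choose times $s_0<s_1<\dots<s_J$, one during each copy of $\eta$, at which $\gamma'$ is at $o$. We call the paths $\gamma'_{[s_{m-1},s_m)}$, for $1\le m\le J$, the \emph{blocks}. Each block starts and ends at $o$, and uses waiting loops of weights
\begin{equation}\label{order}
x_{\sigma_1},\ x_{\sigma_2},\ \dots,\ x_{\sigma_n},\ a,\ b
\end{equation}
in this order, possibly with other edges in between.

\begin{claim}\label{tight}
All but at most $K$ of the blocks consist of loops at $o$ and a single excursion, which reads $w$.
\end{claim}

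\begin{proof}
Consecutive letters of $w$ are distinct. So in order to use the first $n$ loops in \eqref{order}, a block must enter a letter vertex at least $n$ times. It must also return to $o$ from a tail at least once. Hence $\deg_z\ge n+1$ on every block. If equality holds, then the block contains just one excursion, which enters exactly $n$ letter vertices and therefore reads $w$.

We have $\deg_z(\gamma_{[s_0,s_J)})=J(n+1)$. By \eqref{close}, the sum of $\deg_z$ over the blocks is at most $J(n+1)+K$. So equality fails for at most $K$ blocks.
\end{proof}

We call the blocks described in Claim~\ref{tight} \emph{good}.

\begin{claim}\label{drift}
We have $\deg_u\ge1$ on every good block.
\end{claim}

\begin{proof}
By \eqref{order}, the excursion in a good block uses a loop of weight $a$ before a loop of weight $b$. It therefore does not pass through $T_{ba}$. Since $w\in L$, it follows that it does not follow the run of $\cD$ on $w$. So it follows an accepting run $\rho$ of $\cN$ on $w$.

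Since $\deg_v$ vanishes on every subpath of $\gamma$ and $n/2>K$, it follows from \eqref{close} that $\rho$ has no segment of weight $v^m$ with $|m|\ge n/2$. As $w$ is legal, Lemma~\ref{runs}(3) shows that $\wt(\rho)=u^m$ with $m\ge1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{dichotomy}(2)]
By Claim~\ref{tight}, there are at least $J-K=K(K+1)+1$ good blocks, and the other blocks divide them into at most $K+1$ groups of consecutive good blocks. So there are $K+1$ consecutive good blocks. By Claim~\ref{drift}, their concatenation satisfies $\deg_u\ge K+1$. But $\deg_u$ vanishes on every subpath of $\gamma$, and this contradicts \eqref{close}.
\end{proof}

\section{Finite equivalence and the halting problem}

We can now prove the main result.

\begin{theorem}\label{main}
There are a mixing rational Markov chain $G$ and an algorithm which associates to every two-counter machine $M$ a mixing rational Markov chain $G^M$ with $\beta_{G^M}=\beta_G$ and $\Lambda_{G^M}=\Lambda_G$, such that the following are equivalent.
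\begin{enumerate}
\item $M$ halts.
\item $G$ and $G^M$ are almost block isomorphic.
\item $G$ and $G^M$ are finitely equivalent.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $L(M)$ be the set of words $\sigma_1\flat\sigma_2\flat\cdots\sigma_n\flat$, where $n\ge1$ and $\sigma_1\cdots\sigma_n$ is the label of a path in $M$ from the initial vertex. This is a regular language of alternating words, and an automaton for it can be computed from $M$. Let $G:=G_\emptyset$ and $G^M:=G_{L(M)}$. By Lemma~\ref{same}, it only remains to prove the equivalence of the three conditions.

(1)$\implies$(2): If the letters $\flat$ are deleted from a legal prefix of a word in $L(M)$, then the result is the label of an initial segment of the computation of $M$. If $M$ halts, there are thus only finitely many such prefixes, and Theorem~\ref{dichotomy}(1) applies.

(2)$\implies$(3): This holds by definition.

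(3)$\implies$(1): If $M$ does not halt, then the initial segments of its computation give infinitely many legal words in $L(M)$, and Theorem~\ref{dichotomy}(2) applies.
\end{proof}

\begin{corollary}\label{complete}
The set of rational Markov chains which are finitely equivalent to $G$ is a complete recursively enumerable set, and so is the set of finitely equivalent pairs of rational Markov chains. Every relation between Markov chains which is implied by almost block isomorphism and implies finite equivalence is undecidable for mixing rational Markov chains.
\end{corollary}

\begin{proof}
It is decidable whether a given graph and two given homomorphisms form a certificate for two rational Markov chains. Indeed, the absence of diamonds is a reachability question for pairs of vertices, surjectivity on finite paths is an inclusion of regular languages, and the condition on weights only has to be checked on simple cycles. So both sets are recursively enumerable by Proposition~\ref{criterion}. The remaining assertions follow from Theorem~\ref{main}.
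\end{proof}

\begin{remark}
The weights of all the chains $G^M$ lie in one group, generated by $h_1$, $h_2$ and the thirteen numbers \eqref{variables}. We have not tried to minimise its rank, and we do not know whether finite equivalence is decidable for chains whose weights generate a cyclic group. By \cite{MT2}, the chain $G$ in Theorem~\ref{main} cannot be replaced by a Bernoulli shift.
\end{remark}

\section{Invariants of finite equivalence}

We end by drawing some consequences for the classification problem. By an \emph{effective list of tests} we mean an algorithm which, given a positive integer $k$ and two rational Markov chains, always halts and reports whether the pair passes the $k$th test. We require that finitely equivalent pairs pass every test.

\begin{corollary}\label{invariants}
For every effective list of tests there is a mixing rational Markov chain $G'$ with $\beta_{G'}=\beta_G$ and $\Lambda_{G'}=\Lambda_G$ such that $(G,G')$ passes every test, although $G$ and $G'$ are not finitely equivalent.
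\end{corollary}

\begin{proof}
Otherwise, by Theorem~\ref{main}, a machine $M$ would fail to halt if and only if $(G,G^M)$ failed some test. The set of non-halting machines would then be recursively enumerable, which it is not.
\end{proof}

The scaffolds of \cite{MT1} are obtained by a finite procedure, which passes to the chains induced on the faces of a rational polytope and evaluates a given invariant on them. Corollary~\ref{invariants} shows that no such construction is complete for finite equivalence, as long as the resulting invariants can be compared by an algorithm.

\begin{corollary}\label{size}
There is no computable function which, given a rational Markov chain finitely equivalent to $G$, bounds the number of edges in a smallest certificate for it and $G$.
\end{corollary}

\begin{proof}
The statement concerns functions defined for all rational Markov chains. If there were such a function, we could decide whether $G^M$ is finitely equivalent to $G$ by testing finitely many candidates, as in the proof of Corollary~\ref{complete}. This contradicts Theorem~\ref{main}.
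\end{proof}

Two Markov chains have the same \emph{stochastic zeta function} if, for every $n$, their closed paths of length $n$ have the same weights, counted with multiplicity.

\begin{corollary}\label{zeta}
Finite equivalence and almost block isomorphism are undecidable for pairs of mixing rational Markov chains with the same stochastic zeta function.
\end{corollary}

\begin{proof}
Let $H^M$ be the weighted graph obtained from $G^M$ by moving the loop of weight $b$ in $T_{ba}$ from $p_1$ to $p_3$. Its first return loops have the same names, lengths and weights as those of $G$. So $H^M$ is a mixing rational Markov chain, and it is finitely equivalent to $G$ by Proposition~\ref{regular}. By Theorem~\ref{main}, it is therefore not finitely equivalent to $G^M$ if $M$ does not halt. If $M$ halts, then the formulas for $\theta$ in the proof of Theorem~\ref{dichotomy}(1) define a regular weight-preserving bijection from the first return loops of $H^M$ to those of $G^M$, so the two chains are almost block isomorphic.

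For every $M$, the bijection in the proof of Lemma~\ref{same} induces a bijection between the periodic points of $H^M$ and $G^M$ which visit $o$, and this bijection preserves periods and weights. A closed path which avoids $o$ either stays among the letter vertices, where the two graphs agree, or repeats a single waiting loop in a tail. The two graphs have the same number of such loops of weight $a$, and the same number of weight $b$. Hence $H^M$ and $G^M$ have the same stochastic zeta function.
\end{proof}

\end{document}
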